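# Read-once witnesses suffice: approximate counting for branching programs and a dichotomy for regular path queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a fully polynomial randomized approximation scheme (FPRAS) for the acceptance probability of any monotone nondeterministic branching program in which every accepted input has *some* accepting path that reads no variable twice. The program may have cycles, and its other paths may repeat variables freely. The theorem contains the known schemes for #NFA, #nFBDD and two-terminal network reliability. It also gives an FPRAS for reliability with any fixed number of source–sink pairs.

We then classify all regular path queries on probabilistic databases. Under a standard parameterized complexity assumption, such a query has an FPRAS if and only if its critical models have bounded treewidth.

## 1. Introduction

An FPRAS estimates a quantity within a factor $1\pm\varepsilon$, with probability at least $3/4$, in time polynomial in the input size and $1/\varepsilon$.

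### Previous results

Karp and Luby [15] gave an FPRAS for DNF formulas. Arenas, Croquevielle, Jayaram and Riveros [4] gave one for #NFA. Meel and de Colnet extended this to nondeterministic read-once branching programs (nFBDDs) [16], and then to DNNF circuits and context-free grammars [17]. These algorithms rely on a syntactic restriction: *no* derivation reads a variable twice.

Feng, Fu and Guo [9] recently gave an FPRAS for two-terminal reliability in general graphs. Chen and Liu [5] obtained another through matroid intersection. Their method also handles disjoint linkages between two terminal sets when the pairing is not prescribed.

A main motivation for this line of work is query evaluation on probabilistic databases. For *exact* evaluation, there are dichotomies for unions of conjunctive queries [7] and for homomorphism-closed queries on graphs [2]. For *approximation*, Karp–Luby handles every union of conjunctive queries, but recursive queries are much less understood. Amarilli, van Bremen, Gaspard and Meel [1] showed that every unbounded regular path query is at least as hard as two-terminal reliability, and that some are conditionally inapproximable. To my knowledge, no classification was known.

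### New results

A *monotone branching program* is a directed graph with two distinguished nodes $s,t$. Each arc is either unlabelled or labelled by a variable in $[n]$. A path, which may repeat nodes, is *open* in $\omega\subseteq[n]$ if all its labels lie in $\omega$. The program *accepts* $\omega$ if some $s$–$t$ path is open.

**Definition.** The program has *read-once witnesses* if every accepted $\omega$ has an open $s$–$t$ path on which no label repeats.

**Theorem 1.** There is an FPRAS for the following problem. The input is a monotone branching program, promised to have read-once witnesses, and rationals $p_1,\dots,p_n\in[0,1]$. The output is the probability that the program accepts when each $k$ belongs to $\omega$ independently with probability $p_k$.

The hypothesis says exactly that, for all nonnegative variable weights, a shortest-path computation finds the minimum weight of an accepted set. It is the branching-program version of Jukna's read-1 condition [14].

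**Corollary 2.** Each of the following has an FPRAS. In (a) and (b), edges fail independently.

- **(a)** For fixed $d$, the probability that $s_i$ reaches $t_i$ for all $i\le d$, in a directed or undirected graph. This includes connectivity and strong connectivity of any fixed number of terminals.
- **(b)** The probability that a directed graph contains a walk of length $\ell$, where $\ell$ is part of the input.
- **(c)** #nFBDD, and hence #NFA.

Part (a) with $d=1$ is the result of [9], and part (c) recovers [4, 16]. Part (b) settles the case left open in the combined-complexity classification of [1].

We now turn to queries. An *instance* is a finite set of facts over a fixed relational signature. Its elements are those that occur in its facts. Its treewidth and pathwidth are those of its Gaifman graph. A *model* of a Boolean query $Q$ is an instance satisfying $Q$. The problem $\mathrm{PQE}(Q)$ asks for the probability of $Q$ when each fact of an input instance is kept independently with a given rational probability.

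A homomorphism is *fact-injective* if distinct facts have distinct images. A model $W$ is *critical* if every fact-injective homomorphism from a model to $W$ is an isomorphism. Informally, no fact of $W$ can be deleted and no element can be split.

The lower bounds use the randomized form of $\mathrm{FPT}\ne\mathrm W[1]$:

**(H)** Clique, parameterized by solution size, has no bounded-error randomized fixed-parameter algorithm.

**Theorem 3.** Let $Q$ be closed under homomorphisms and definable in monadic second-order logic.

1. If its critical models have bounded pathwidth, then $\mathrm{PQE}(Q)$ has an FPRAS.
2. If they have bounded treewidth, then $\mathrm{PQE}(Q)$ has a randomized approximation scheme running in time $|I|^{O(\log|I|)}\mathrm{poly}(1/\varepsilon)$ on input $I$.
3. If they have unbounded treewidth, then under (H), $\mathrm{PQE}(Q)$ has no FPRAS.

A *regular path query* asks whether an edge-labelled directed graph contains a walk whose label belongs to a fixed regular language. For these queries the classification is complete.

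**Theorem 4.** If the critical models of a regular path query $Q$ have bounded treewidth, then they have bounded pathwidth. Hence, under (H), $\mathrm{PQE}(Q)$ has an FPRAS if and only if its critical models have bounded treewidth.

I do not know whether part 2 of Theorem 3 can be made polynomial in general. Theorem 1 concerns programs, so it does not subsume the circuit result [17]. Its running time is also worse than that of the specialized algorithm in [9].

### Method

The algorithm is a random walk on pairs consisting of a node and an input that reaches it. It learns one weight per node, in the spirit of Jerrum, Sinclair and Vigoda [13]. The first version of [9] also took an approach in that spirit. The analysis uses canonical accepting paths, like the derivation paths of [16].

The main new ingredient is Lemma 6. It transports a random accepted input to an unconditioned input by retracting the canonical path while deleting variables at random. No state is overloaded along the way.

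## 2. A transport lemma

We first normalize the program. Delete arcs whose variable has probability 0, and erase labels of probability 1. If the program now accepts everything or nothing, we are done. Otherwise, eliminate unlabelled arcs by the usual closure construction, which preserves the label sequences of accepting paths. Finally, delete nodes not reachable from $s$. All these operations preserve read-once witnesses.

We now have $N$ nodes and $m$ labelled arcs, with $s\ne t$ and all $0<p_k<1$. Let $\mu$ be the product measure. Define
$$A_v=\{\omega:\text{some $s$–$v$ path is open in }\omega\},\qquad Z_v=\mu(A_v),\qquad Z=Z_t.$$
Let $C_v$ be the probability that some $v$–$t$ path is open. Harris's inequality [12] says that increasing events are positively correlated under $\mu$. It gives
$$Z_vC_v\le Z. \tag{1}$$

### Canonical paths

Order paths first by length and then lexicographically by their arcs. For $\omega\in A_v$, let $\pi_v(\omega)$ be the first open $s$–$v$ path. We use three properties.

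- **(P1)** A prefix of $\pi_t(\omega)$ that ends at $u$ equals $\pi_u(\omega)$.
- **(P2)** If $z\subseteq\omega$ contains the labels of $\pi_u(\omega)$, then $\pi_u(z)=\pi_u(\omega)$.
- **(P3)** No label repeats on $\pi_t(\omega)$.

The first two are immediate. For (P3), the label set $\Lambda$ of $\pi_t(\omega)$ is accepted, so it has a read-once accepting path. That path is open in $\omega$ and has at most $|\Lambda|$ arcs. Thus $\pi_t(\omega)$ also has at most $|\Lambda|$ arcs.

### Thinning

Identify sets with indicator vectors. A *rule* is a sequence of functions $r_k(\omega_1,\dots,\omega_{k-1})\in[p_k,1]$. Its *law* generates the bits in order, setting $\omega_k=1$ with probability $r_k$.

Let $\xi_1,\dots,\xi_n$ be uniform on $[0,1]$, independent of each other and of $\omega$. The *thinning* of $\omega$ by the rule is
$$z=\{k\in\omega:\ \xi_k\le p_k/r_k(\omega)\}.$$

**Lemma 5.** If $\omega$ has the law of the rule, then its thinning has law $\mu$.

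*Proof.* Given $\omega_{<k}$ and $\xi_{<k}$, which determine $z_{<k}$, the probability that $k\in z$ is $r_k\cdot p_k/r_k=p_k$. ∎

A nonempty increasing event $B$ defines a rule
$$r^B_k=\mu(\omega_k=1\mid B,\ \omega_{<k}),$$
where we set $r_k^B=p_k$ if the condition has probability zero. We have $r^B_k\ge p_k$ because $B$ is increasing. The law of this rule is $\mu(\cdot\mid B)$. If $B$ does not depend on variable $k$, then $r_k^B=p_k$, so thinning never deletes $k$.

### The state graph

A *state* is a pair $(v,z)$ with $z\in A_v$. Distinct states are adjacent in the following two cases:

- $(v,z)$ and $(v,z')$ are adjacent if $z,z'$ differ in one variable.
- $(u,z)$ and $(v,z\cup\{e\})$ are adjacent if there is an arc from $u$ to $v$ labelled $e$.

This undirected graph has maximum degree at most $\Delta=n+3m$. Put $K=(n+1)m+1$.

**Lemma 6 (transport).** There is a random sequence of states, with at most $n(n+1)$ steps, such that:

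1. consecutive states are equal or adjacent;
2. the first state is $(t,\omega)$ with $\omega\sim\mu(\cdot\mid A_t)$;
3. the last state is $(s,z)$ with $z\sim\mu$;
4. the expected number of visits to any state $(v,z)$ is at most $K\mu(z)/Z_v$.

*Proof.* For a path $P$ from $s$ to $u$, let $B_P$ be the event that some open $u$–$t$ path avoids all labels of $P$. This event is increasing and does not depend on the variables labelling $P$. Also $\mu(B_P)\le C_u$.

Draw $\omega\sim\mu(\cdot\mid A_t)$ and one vector $\xi$, which is used for all thinnings. If $P$ is a prefix of $\pi_t(\omega)$, then $\omega\in B_P$ by (P3). Let $z_P$ be the thinning of $\omega$ by $r^{B_P}$.

For the full path, $B_P$ always holds, so $z_P=\omega$. For the empty path, $B_P=A_t$, so $z_P\sim\mu$ by Lemma 5. We join these two ends by removing one arc at a time.

*Removing an arc.* Let $Pa$ be a prefix of $\pi_t(\omega)$, where the arc $a$ goes from $u$ to $v$ and has label $e$. Put
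$$B=B_P,\qquad B'=B_{Pa}\cap\{\omega_e=1\}.$$
Since $e$ is not a label of $P$, we have $\omega\in B'\subseteq B$.

For $0\le j\le n$, consider the hybrid rule that uses $r_k^B$ for $k\le j$ and $r_k^{B'}$ for $k>j$. Let $y^j$ be the thinning of $\omega$ by this rule. Then:

- Each $y^j$ contains the labels of $P$, since neither event depends on those variables. Thus $(u,y^j)$ is a state.
- The sets $y^{j-1}$ and $y^j$ can differ only in variable $j$.
- We have $y^n=z_P$.
- We have $y^0\cup\{e\}=z_{Pa}$. Indeed, $B_{Pa}$ does not depend on $e$, so along $\omega$ the rules of $B'$ and $B_{Pa}$ agree at every other variable.

Hence
$$(v,z_{Pa}),\ (u,y^0),\ (u,y^1),\dots,(u,y^n)$$
is a valid sequence. Concatenating these sequences over the at most $n$ arcs of $\pi_t(\omega)$ proves properties 1–3.

*Counting visits.* Fix $P$, $a$ and $j$, and let $\nu$ be the law of the hybrid rule. For every $\omega\in B'$,
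$$\nu(\omega)=\mu(\omega)\cdot\frac{\mu(B\mid\omega_{\le j})}{\mu(B)}\cdot\frac1{\mu(B'\mid\omega_{\le j})}\ \ge\ \frac{\mu(\omega)}{\mu(B)},$$
because $B'\subseteq B$. Let $\kappa(\omega,z)$ be the probability that the hybrid rule thins $\omega$ to $z$. By Lemma 5 and (1),
$$
\Pr\big[\pi_t(\omega)\text{ begins with }Pa,\ y^j=z\big]
\le\frac{\mu(B)}Z\sum_\omega\nu(\omega)\kappa(\omega,z)
=\frac{\mu(B)\mu(z)}Z\le\frac{\mu(z)}{Z_u}.
$$
By (P1) and (P2), this probability is zero unless $P=\pi_u(z)$. So at most one prefix $P$ contributes to a given state $(u,z)$.

There are at most $(n+1)m$ choices of $(a,j)$. The initial state contributes a further $\mu(z)/Z_t$ at node $t$. This proves property 4. ∎

## 3. The algorithm: proof of Theorem 1

Give each node a weight $\lambda_v>0$, with $\lambda_s=1$. Give each state the weight $w(v,z)=\lambda_v\mu(z)$. Call the weights *adequate* if
$$\lambda_vZ_v\ge\frac1{8N}\quad\text{for every }v.$$

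Let $M$ be the Metropolis chain that moves from $x$ to each neighbour $y$ with probability $\Delta^{-1}\min\{1,w(y)/w(x)\}$, and otherwise stays at $x$. A step takes polynomial time, since membership in $A_v$ is a reachability test. The chain is reversible with respect to $w$. Its Dirichlet form is
$$\mathcal E(F)=\langle F,(I-M)F\rangle_w=\frac1\Delta\sum_{\text{edges }\{x,y\}}\min\{w(x),w(y)\}\,\big(F(x)-F(y)\big)^2.$$
Write $\bar F_v$ for the mean of $F(v,\cdot)$ under $\mu(\cdot\mid A_v)$. Put $\Gamma=16NK\Delta\, n(n+1)$.

**Lemma 7.** If the weights are adequate, then $(\bar F_t-\bar F_s)^2\le\Gamma\,\mathcal E(F)$ for every $F$.

*Proof.* The sequence of Lemma 6 visits a state $x$ at most $8NKw(x)$ times in expectation. Each visit accounts for at most two edge traversals. So an edge $\{x,y\}$ is traversed at most $16NK\min\{w(x),w(y)\}$ times in expectation. The difference $\bar F_s-\bar F_t$ is the expected sum of at most $n(n+1)$ increments of $F$. Apply Cauchy–Schwarz. ∎

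Fix $0<\varepsilon\le1$ and put $\gamma=(\varepsilon/64)^2/(2\Gamma)$. A *trial* starts at $(s,z)$ with $z\sim\mu$ and runs $M$, stopping with probability $\gamma$ before each step. Let $q_v$ be the probability that the trial stops at node $v$.

**Lemma 8.** For any weights, $q_v\le\lambda_vZ_v$. For adequate weights,
$$\left|\frac{q_t}{\lambda_tZ}-q_s\right|\le\frac\varepsilon{64}.$$

*Proof.* Let $\mathbf 1_s$ indicate the states at node $s$. By reversibility, the final distribution has density
$$g=\gamma\sum_{i\ge0}(1-\gamma)^iM^i\mathbf 1_s$$
with respect to $w$. Thus $0\le g\le1$ and $q_v=\lambda_vZ_v\bar g_v$. This gives the first claim.

We also have $(1-\gamma)(I-M)g=\gamma(\mathbf 1_s-g)$. Therefore
$$\mathcal E(g)\le\frac\gamma{1-\gamma}\langle g,\mathbf 1_s\rangle_w\le2\gamma.$$
Apply Lemma 7, using $\lambda_s=Z_s=1$. ∎

**Algorithm.** Let $p_*=\prod_kp_k$. Start with $\lambda_v=1/p_*$ for every $v\ne s$, and repeat the following round.

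1. Use independent trials to estimate every $q_v$ within additive error $\varepsilon/(1000N)$. Call the estimates $\hat q_v$.
2. If some $v\ne s$ has $\hat q_v>1/(2N)$, halve its weight and start a new round.
3. Otherwise, output $\hat q_t/(\lambda_t\hat q_s)$.

**Correctness.** Suppose all estimates are accurate. The initial weights are adequate because $Z_v\ge p_*$. Just before $\lambda_v$ is halved, Lemma 8 gives $\lambda_vZ_v\ge q_v\ge1/(4N)$. So the weights stay adequate. In particular, every weight stays at least $1/(8N)$, and the number of rounds is at most
$$R=N\lceil\log_2(8N/p_*)\rceil+1.$$

In the last round, $q_v\le3/(4N)$ for all $v\ne s$, so $q_s\ge1/4$. Lemma 8 now gives
$$\frac{q_t}{\lambda_tq_s}\in(1\pm\varepsilon/16)Z.$$
Together with adequacy, this implies $q_t\ge1/(40N)$. Hence $\hat q_t$ and $\hat q_s$ have relative error at most $\varepsilon/25$, and the output lies in $(1\pm\varepsilon)Z$.

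**Running time.** Stop after at most $R$ rounds. By Hoeffding's inequality, $O(N^2\varepsilon^{-2}\log(NR))$ trials per round make all estimates accurate with probability at least $7/8$. A trial has expected length at most $1/\gamma$, so the expected running time has a polynomial bound. Abort at eight times that bound. By Markov's inequality, the total failure probability is at most $1/4$. ∎

## 4. Queries and reliability

We use two observations about a homomorphism-closed query.

First, **every model $D$ receives a fact-injective homomorphism from a critical model.** Among the models with such a map to $D$, choose $W$ with the fewest facts and, subject to that, the most elements. A fact-injective map from another model to $W$ must be bijective on facts, and hence surjective on elements. By the second choice it is bijective on elements, so it is an isomorphism.

Second, **every homomorphism from a model to a critical model is onto.** Its image is a model, and the inclusion of that image is fact-injective.

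### Proof of Theorem 3, parts 1 and 2

Suppose the critical models have treewidth less than $k$. We describe instances by terms that are read from the root, with $k$ registers initially holding distinct elements. There are four kinds of symbol:

- a unary symbol that puts a fresh element in a specified register;
- a unary symbol that adds a fact on specified registers;
- a binary symbol that passes the registers to both children;
- a leaf.

A tree decomposition of a nonempty critical model $W$ gives a term that lists each fact exactly once and has at most $|W|$ leaves. A path decomposition of width less than $k$ gives a term with one leaf. By Courcelle's theorem [6], the terms describing models of $Q$ form a regular tree language. Fix a nondeterministic top-down automaton for it.

Given an instance $D$, build a program whose variables are the facts of $D$. Its nodes are stacks of at most $H$ pairs. Each pair consists of an automaton state and an assignment of elements of $D$ to the registers. An extra source has unlabelled arcs to all one-pair stacks with an initial state. The target is the empty stack.

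Each other arc applies an automaton transition to the top pair:

- A fresh-element symbol reassigns its register to any element of $D$.
- A fact symbol requires the resulting fact to belong to $D$, and that fact labels the arc.
- A binary symbol replaces the pair by its two children, in either order.
- A leaf removes the pair.

An accepting path describes a model and a homomorphism from it into the set of labels on the path. So every accepted subinstance satisfies $Q$.

Conversely, let $\omega\subseteq D$ satisfy $Q$. Take a critical model $W$ with a fact-injective map to $\omega$. Its term yields an accepting path on which no label repeats, provided $H$ is large enough.

For bounded pathwidth, choose $k$ above the pathwidth bound and take $H=1$. For bounded treewidth, process the child with fewer leaves first. Then $H=1+\lfloor\log_2|D|\rfloor$ suffices.

The program has read-once witnesses and size $|D|^{O(H)}$. Apply Theorem 1. ∎

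### Proof of Theorem 3, part 3

We use Grohe's theorem [11]. Let $\mathcal C$ be a recursively enumerable class of structures of bounded arity whose cores have unbounded treewidth. Then deciding whether $A\in\mathcal C$ maps homomorphically to an arbitrary structure $B$ is W[1]-hard, parameterized by $|A|$.

For each critical model $W$, form $W^*$ by giving every fact its own relation symbol, which also records the original symbol. The only endomorphism of $W^*$ is the identity, so $W^*$ is a core. Criticality is decidable, so Grohe's theorem applies to these structures.

Given $W^*$ and $B$, construct an instance $D$ as follows. For each fact $\varphi=R(w_1,\dots,w_r)$ of $W$, and each tuple $(b_1,\dots,b_r)$ in the relation of $B$ named by $\varphi$, include the fact
$$R\big((w_1,b_1),\dots,(w_r,b_r)\big).$$

Projection maps $D$ to $W$, so every model contained in $D$ has at least $|W|$ facts. If one has exactly $|W|$ facts, its projection is fact-injective and hence an isomorphism. The inverse gives a homomorphism $W^*\to B$. Conversely, such a homomorphism gives a copy of $W$ in $D$.

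Give every fact probability $p=2^{-|D|-2}$. If $W^*\to B$, the probability of $Q$ is at least $p^{|W|}$. Otherwise it is at most
$$2^{|D|}p^{|W|+1}=p^{|W|}/4.$$
An FPRAS distinguishes these cases, contradicting (H). ∎

### Proof of Corollary 2

**(a)** Mark the terminals by unary facts $S_i,T_i$ of probability 1. Use the query “for each $i$, some $S_i$-element reaches some $T_i$-element.” The edges of a critical model form an edge-minimal solution for $d$ terminal pairs.

Feldmann and Marx [8] proved that a directed edge-minimal solution has cutwidth at most $7d$. Its pathwidth is therefore at most $7d$. In the undirected case, represent each edge by one fact that may be traversed in either direction. Minimal solutions are then forests with at most $2d$ leaves, which also have bounded pathwidth. Apply Theorem 3(1).

**(b)** Label program arcs by graph edges. Take the union of a layered program for walks of length $\ell$ and, for each vertex, a program for nonempty closed walks through it. Omit the layered program if $\ell$ is at least the number of vertices.

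The union accepts exactly the subgraphs with a walk of length $\ell$. If such a subgraph has a directed cycle, a simple cycle is a read-once witness. Otherwise the walk itself repeats no edge. Apply Theorem 1.

**(c)** Complete the nFBDD so that every accepting path reads all $n$ variables exactly once [16]. Treat its $2n$ literals as independent variables of probability $p$. If it has $c$ models, the resulting monotone program satisfies
$$cp^n(1-p)^n\le Z\le cp^n.$$
Take $p=\varepsilon/(3n)$ and apply Theorem 1 with error $\varepsilon/3$. ∎

## 5. Regular path queries: proof of Theorem 4

Fix a regular language $L$. We may assume it does not contain the empty word. Call a walk *accepted* if its label is in $L$. Assume throughout that all critical models have treewidth at most $k$.

We first show that the treewidth bound forces a rerouting property. We then use that property to exclude deep binary trees from critical models. Rerouting arguments for particular connectivity problems appear in [3, 8, 10].

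### 5.1 Rerouting

A *bare path* is a simple directed path whose vertices all have in-degree and out-degree one in the ambient graph.

A *pattern of length $r$* consists of edges $x_1,y_1,\dots,x_r,y_r$, where $x_i$ and $y_i$ have the same label, in one of two arrangements.

- **Parallel.** The $x_i$ occur in order on one bare path, and the $y_i$ occur in order on a disjoint bare path. The *gaps* lie between consecutive $x_i$ and between consecutive $y_i$.
- **Serial.** The edges occur in the order $x_1,y_1,\dots,x_r,y_r$ on one bare path. The *gaps* lie between $x_i$ and $y_i$.

A gap consists of the vertices between its two edges, excluding their endpoints. We require at least one such vertex between any two consecutive pattern edges on a path.

**Lemma 9.** There is a constant $r$ with the following property. If a model $U$ contains a pattern of length $r$, then one can identify some of the pairs $x_i,y_i$ and delete one gap so that the result is a model.

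*Proof.* Fix a morphism to a finite monoid $S$ that recognizes $L$. The *value* of a walk is the image of its label in $S$. Choose a square $q=\ell^2$ with $\ell>k$ and $q\ge8|S|+10$.

Let $\alpha,\beta\in\{x,y\}$ and $i<j$. If $\alpha_i$ and $\beta_j$ lie on the same path of the pattern, call the subpath from the head of $\alpha_i$ to the tail of $\beta_j$ a *link of type $\alpha\beta$*.

By Ramsey's theorem, for large enough $r$ we can keep $2q+2$ pairs, renumbered $0,\dots,2q+1$, with two properties. All their edges have the same label. Links of the same type have the same value, the same set of prefix values, and the same set of suffix values.

*A test model.* Call the edges $x_0,\dots,x_q$ and $y_{q+1},\dots,y_{2q+1}$ *ports*. In the parallel case, $y_0$ and $x_{2q+1}$ are also ports. Ports of index 0 are *entrances*, and ports of index $2q+1$ are *exits*.

Let $X$ be the subpath from $x_1$ through $x_q$. Let $Y$ be the subpath from $y_{q+1}$ through $y_{2q}$. Form a model $D$ by identifying the ports of $X$ with those of $Y$, with one shared edge for each cell of an $\ell\times\ell$ grid. Arrange that $X$ snakes through the rows and $Y$ snakes through the columns. Then $X\cup Y$ has the grid as a minor, so its treewidth exceeds $k$.

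Take a critical model with a fact-injective map to $D$. Let $\rho$ be the image of an accepted walk in it. The walk $\rho$ cannot contain both $X$ and $Y$ as consecutive subwalks. If it did, fact-injectivity would make their lifts a copy of $X\cup Y$ inside a critical model.

*Runs.* If $\rho$ uses no port, it is a walk of $U$ that misses some gap, and we are done. Otherwise, $\rho$ consists of *runs*, together with pieces outside the entrance-to-exit stretches. A run is a sequence of passages through ports, joined by links.

The first run may begin with a suffix of a link, and the last may end with a prefix. A run is *complete* if it goes from an entrance to an exit. A passage has type $\alpha\beta$ if it enters on side $\alpha$ and leaves on side $\beta$. At the ends of $\rho$, choose any available side that is otherwise unspecified.

We mark one item in every complete run.

- In the parallel case, suppose that $\rho$ does not contain $Y$; the other case is symmetric. A complete run using only $yy$ links would contain $Y$. So we can mark an $xx$ link.
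- In the serial case, consider a complete run with no $xy$ passage. Followed from its entrance, it contains $X$. Followed backwards from its exit, it contains $Y$. This is impossible, so we can mark an $xy$ passage.

Regard each run as a formal sequence of types and values. Protect its first and last passages, and also the marked passage or the two ends of the marked link. The other passages form at most two blocks.

Suppose two passages in one block have the same type, and the run has the same accumulated value just after each. Delete everything after the first, up to and including the second. This preserves the value of the run and the compatibility of consecutive types. Repeating this leaves at most $8|S|+4$ passages.

*Placing the runs.* Return to $U$ and identify $x_i$ with $y_i$ for $1\le i\le2q$. Each shortened run can be realized at any increasing sequence of indices, provided entrances stay at 0, exits stay at $2q+1$, and other passages use indices in $[1,2q]$. A partial link is replaced by one of equal value, taken from a link of the same type to or from the neighbouring index. All run values are preserved, and the outside pieces are unchanged. The new walk is therefore accepted.

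Place an incomplete run at the largest possible indices if it has an exit, and at the smallest possible indices otherwise. It then stays away from indices $q$ and $q+1$.

In the parallel case, place each complete run so that its marked link goes from an index at most $q$ to an index at least $q+1$. The link from $y_q$ to $y_{q+1}$ is then unused.

In the serial case, place each marked passage at index $q$. The gap between $x_q$ and $y_q$ is then unused.

In both cases, an original gap can be deleted. ∎

### 5.2 Two elementary facts

**Intersection bound.** Consider a family of $f$ connected subgraphs of a graph of treewidth at most $k$. Suppose each vertex belongs to at most $b+1$ members. Then at most $(k+1)(b+1)f$ pairs of members intersect.

To see this, replace each bag of a tree decomposition by the members that meet it. The result is a tree decomposition of the intersection graph, with bags of size at most $(k+1)(b+1)$.

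**Rank.** Let $A$ be a set of nodes of a rooted tree. Its *rank* is the largest number of levels of a complete binary tree contained in $A$ under the ancestor order. Rank is subadditive under unions.

Indeed, colour a complete binary tree with $a+b+1$ levels red and blue. It contains a red tree with $a+1$ levels or a blue tree with $b+1$ levels. This follows by induction, applied to the two subtrees of the root.

### 5.3 Excluding deep trees

Suppose the critical models have unbounded pathwidth. Graphs excluding a fixed forest as a minor have bounded pathwidth [18]. So, for every $d$, the underlying graph of some critical model $W$ contains a subdivision $B$ of the complete binary tree of height $d$.

To avoid tracking Ramsey bounds, we regard all objects as sequences indexed by $d$ and fix a nonprincipal ultrafilter. Statements are required to hold for almost all $d$, meaning on a set in the ultrafilter. A number is *bounded* if it is at most some constant for almost all $d$. Otherwise it is *large*. Every finite case distinction then has one answer for almost all $d$.

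*Nodes* are the nodes of the unsubdivided tree. Write $B_u$ for the subtree of $B$ rooted at node $u$. A *large tree* is a set of nodes forming a complete binary tree of large height under the ancestor order.

#### Step 1: choose a minimal presentation

A *presentation* consists of:

- a model $U$;
- a homomorphism $h:U\to W$ with at most $b$ preimages per vertex;
- boundedly many disjoint bare paths in $U$, called *tracks*, covering all but boundedly many vertices.

Here $b$ is the number of states of a fixed automaton for $L$. A presentation exists: unfold a shortest accepted walk of $W$ into a path. Every such map $h$ is onto, because $W$ is critical.

An *interval* is a subpath of a track. It *meets* a node $u$ if its image intersects $B_u$. A single vertex meets only a chain of nodes, which has rank at most one.

For a large tree $T$, let $c(U,T)$ be the largest number of disjoint intervals that all meet every node of some large tree contained in $T$.

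This number is at most $(k+1)(b+1)$. To see this, apply the intersection bound to the images of the intervals and arbitrarily many disjoint subtrees $B_u$. It is at least one, by surjectivity and subadditivity of rank. Choose a presentation and a large tree $T$ that minimize $c=c(U,T)$.

Call an interval *rich* if the nodes of $T$ that it meets have large rank. Removing boundedly many end vertices preserves richness.

> **(∗)** No pattern of length $r$ on the tracks has $h(x_i)=h(y_i)$ for every $i$ and all its gaps rich.

Suppose such a pattern exists. Lemma 9 gives a model $U'$ in which a rich gap $J$ has been deleted. The map $h$ descends to $U'$. Removing $J$ and the endpoints of the pattern edges from the old tracks gives a presentation.

Let $T'\subseteq T$ be a large tree whose nodes are all met by $J$. Any family of intervals witnessing $c(U',T')$ can be extended by $J$ to a family in $U$. Thus $c(U',T')<c$, a contradiction. This proves (∗).

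Choose disjoint intervals $I_1,\dots,I_c$ witnessing $c$, and shrink $T$ so that they all meet every node. Shrinking $T$ preserves (∗) and the maximality of $c$.

Call a node *high* if its height in $T$ is large. We will repeatedly use this observation: if $A\subseteq T$ has large rank and $A'$ has bounded rank, then $A\setminus A'$ contains a high node. Indeed, the top half of a large tree in $A$ consists of high nodes and cannot lie in $A'$.

Outside the interiors of the $I_j$, the graph $U$ consists of boundedly many intervals and vertices. By maximality of $c$, the nodes they meet have bounded rank. Replace $T$ by the subtree at a high node that none of them meets. Now, for every $u\in T$, all preimages of vertices of $B_u$ lie in the interiors of the $I_j$.

Let $I_j(u)$ be the smallest subinterval of $I_j$ containing all such preimages in $I_j$. These intervals are nonempty and shrink when $u$ is replaced by a descendant. If $u$ is high, they are rich.

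#### Step 2: order the subtrees

Two incomparable high nodes $u,v$ have high descendants $u',v'$ with $I_j(u')\cap I_j(v')=\varnothing$ for all $j$.

It suffices to arrange this for one $j$ at a time. Let $H$ be the smaller number of levels in the subtrees of $T$ at $u$ and $v$. Grow a prefix of $I_j$ until the nodes it meets have rank at least $H/2$ in one of these subtrees, say that of $u$. Their rank in the subtree of $v$ is at most $H/2+1$. So the remaining suffix meets a set of large rank there.

By maximality of $c$, the nodes met by both the prefix and the suffix have bounded rank. We can therefore choose a high $u'$ not met by the suffix and a high $v'$ not met by the prefix, as required.

For $\sigma\in\{+,-\}^c$, a *$\sigma$-row* is a sequence of incomparable high nodes whose intervals in each $I_j$ are disjoint and ordered. The order is forward if $\sigma_j=+$, and backward otherwise. Repeated use of the separation above, followed by the Erdős–Szekeres theorem, gives rows of every constant length below every high node.

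We also need a stabilization principle. Suppose each of finitely many properties passes from a high node to its ancestors, and every high node has at least one of them. After restricting to the subtree at some high node, one property holds at every high node. To prove this, consider the properties in turn. If one fails at a high node, restrict to that node's subtree, where it fails everywhere.

Apply this to the properties “there are $\sigma$-rows of every constant length below this node.” We may then fix one $\sigma$ for all high nodes. From now on, *row* means $\sigma$-row. Define *left* and *right* on each $I_j$ so that rows run from left to right.

#### Step 3: exclude chords that span a subtree

An *$(i,j)$-chord* is a pair of distinct edges $x\in I_i$, $y\in I_j$ with $h(x)=h(y)$. It *belongs to* $u$ if this image has an endpoint in $B_u$. It *spans* $v$ if $x$ has an endpoint left of $I_i(v)$ and $y$ has an endpoint right of $I_j(v)$.

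**Claim.** For some high node $u$, no chord belonging to $u$ spans a high descendant of $u$.

Suppose not. By stabilization, we may fix $(i,j)$ so that every high node has an $(i,j)$-chord that belongs to it and spans a high descendant. There are three cases.

- **$i=j$.** Take a row of length $2r$, and choose such a chord for every second node. These chords form a serial pattern. Each gap contains the interval of a spanned high node, apart from at most two end vertices. So every gap is rich.

- **$i\ne j$ and $\sigma_i=\sigma_j$.** The same choice gives a parallel pattern. Its gaps are rich because of the unused nodes of the row.

- **$\sigma_i\ne\sigma_j$.** Choose a chord belonging to a high node $u_1$ and spanning a high descendant $v$. Choose a row $(a,u_2,a')$ below $v$, and repeat from $u_2$. The successive edges on $I_i$ move right, while those on $I_j$ move left. Since the signs differ, these moves have the same direction along the two tracks. After $r$ steps we have a parallel pattern. The intervals $I_i(a)$ and $I_j(a')$ from each step make its gaps rich.

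Each case contradicts (∗). This proves the claim.

#### Step 4: contradict the treewidth bound

Let $u_0$ be the node given by the claim, and fix a constant $N$. For $i=1,\dots,N$, choose a row $(a_i,u_i,a_i')$ below $u_{i-1}$.

Let $\Pi_i$ be the path in $B$ from $a_i$ to $a_i'$. It lies in $B_{u_{i-1}}\setminus B_{u_i}$, so these $N$ paths are disjoint. Finally, choose a row $v_1,\dots,v_N$ below $u_N$.

We show that, for all $i,l\le N$, the path $\Pi_i$ intersects $h(I_j(v_l))$ for some $j$.

Identify all edges of $U$ that have the same image. The quotient is a model with a fact-injective map to $W$, so criticality makes it isomorphic to $W$. Consequently, $\Pi_i$ lifts to a sequence of vertices of $U$, all mapped into $\Pi_i$, with two kinds of step:

- following an edge of $U$ in either direction;
- moving between corresponding endpoints of a chord belonging to $u_0$.

The sequence stays in the interiors of the $I_j$. It starts to the left of the intervals $I_j(v_l)$ and ends to their right. An edge step cannot jump over one of these nonempty intervals. By the claim, a chord step cannot go from left to right either. So the sequence enters some $I_j(v_l)$, as required.

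Now consider the $N$ paths $\Pi_i$ and the $cN$ connected subgraphs $h(I_j(v_l))$. At least $N^2$ pairs intersect, and each vertex belongs to at most $b+1$ members. The intersection bound gives
$$N^2\le(k+1)(b+1)(c+1)N.$$
This fails for a sufficiently big constant $N$. Hence the critical models have bounded pathwidth. The dichotomy now follows from Theorem 3. ∎
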